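\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Unlikely intersections and Frobenius flocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a curve in a torus in characteristic $p$ has infinitely many points satisfying two independent multiplicative relations if and only if its image in some quotient torus of dimension at least two is defined over a finite field. This proves a conjecture of Masser, in a sharper form. The same criterion holds in every semiabelian variety over $\Fb$. We also prove the additive conjecture of Brownawell and Masser, and a version of Masser's conjecture for subvarieties of any dimension.

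The proofs extend the Frobenius flocks of algebraic matroid theory from coordinate directions to formal subgroups.
\end{abstract}

\maketitle

\section{Introduction}
In 1999, Bombieri, Masser and Zannier \cite{BMZ99} began to study the points of a curve $C\subseteq\Gm^n$ whose coordinates satisfy two independent multiplicative relations. Their work became a model case of the conjectures of Zilber and Pink \cite{Zilber,Pink}, and in characteristic $0$ it is now complete: there are only finitely many such points, unless $C$ lies in a proper algebraic subgroup. This is due to Maurin \cite{Maurin} over $\overline{\Q}$, was extended to $\mathbb{C}$ in \cite{BMZ08}, and was carried over to semiabelian varieties by Barroero, K\"uhne and Schmidt \cite{BKS}. Much less has been known in positive characteristic.

Let $K$ be an algebraically closed field of characteristic $p>0$. For a commutative algebraic group $G$, let $G^{[r]}$ be the union of its algebraic subgroups of codimension at least $r$, and write $X/H$ for the closure of the image of a subvariety $X$ in a quotient $G/H$. Maurin's theorem fails over $K$. The line $x_1+x_2=1$ in $\Gm^2$ has infinitely many points over $\Fb$, and all of them are torsion points. More generally, $C\cap G^{[2]}$ is infinite as soon as $C/H$ is defined over $\Fb$ for some connected subgroup $H$ of codimension at least $2$.

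Masser \cite{Masser} conjectured that $C\cap(\Gm^n)^{[2]}$ is finite if any two multiplicatively independent monomials are algebraically independent over $\F_p$ on $C$. He proved this for $n=3$, and for certain lines in higher dimension. Brownawell and Masser \cite{BM} made a similar conjecture for $\Ga^n$, with monomials replaced by linear forms over the ring $\F_p[F]$ generated by the Frobenius map, and they too settled the case $n=3$. We know of no later proof of either conjecture.

Masser's hypothesis is not necessary for finiteness. It fails, for instance, for $C_1\times\{(s,1-s)\}$ with $s\in K\setminus\Fb$, whatever the curve $C_1$ is. For such products the problem includes the Mordell--Lang problem with division points, which for tori is the subject of \cite{AV,Hrushovski,MS,GM}.

In this paper we find the exact condition. For any semiabelian variety $G$ over $\Fb$ and any irreducible curve $C\subseteq G_K$, we show that
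\[
C\cap G^{[2]}\text{ is infinite}\quad\Longleftrightarrow\quad C/H\text{ is defined over $\Fb$ for some connected $H$ of codimension}\geq 2
\]
(Theorem \ref{thm:curve}). Masser's conjecture follows (Corollary \ref{cor:masser}). We also prove its analogue for subvarieties of arbitrary dimension (Theorem \ref{thm:higher}), and the conjecture of Brownawell and Masser (Theorem \ref{thm:additive}).

To see where the difficulty lies, suppose that $C\subseteq\Gm^n$ is the generic member of a pencil of curves on a surface $X$ over $\Fb$. A point of $C$ with two relations spreads out to a curve on $X$ on which two monomials are constant, so their logarithmic Jacobian determinant vanishes along this curve. That determinant depends only on the exponents modulo $p$, which suggests that there are finitely many such curves. However, the determinant may vanish on all of $X$, even if the monomials are algebraically independent.

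The same obstacle is familiar from algebraic matroids. Following Lindstr\"om \cite{Lindstrom}, Bollen, Draisma and Pendavingh \cite{BDP} overcome it by applying a different power of the Frobenius map to each coordinate of a variety. The tangent spaces of all these twists form a {\em Frobenius flock}. They vary monotonically with the twist, and together they recover the algebraic dependences which a single tangent space misses.

We use this idea twice. First, an infinite sequence of subgroups has a formal subgroup $B$ as a limit, and we twist along $B$ rather than along coordinates. The resulting tangent spaces stabilize, and this yields a lower bound on a transcendence degree (Theorem \ref{thm:flock}). That bound is enough for both conjectures. Second, the exact criterion has to deal with points of unbounded inseparability degree. There we twist the constant coordinates of $C$, and only those, by unbounded powers of the Frobenius map before we apply the bound.

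Theorem \ref{thm:flock} is an inequality of Ax--Schanuel type, and serves here as a tool. Its model is Ax's theorem on analytic subgroups in characteristic $0$ \cite{Ax}, from which we borrow the idea that a rational function which is constant along a Zariski dense leaf must be constant. Kowalski \cite{Kowalski} proved a version of Ax's theorem in characteristic $p$ for a class of formal maps that includes raising to $p$-adic powers, and a differential Galois version appears in \cite{BNS}. We give a full proof of the form that we need. The passage from such inequalities to finiteness statements goes back to \cite{Zilber,BMZ07,Kirby} in characteristic $0$, and our use of separably closed fields and their infinitely $p$-divisible elements follows \cite{AV,Hrushovski}.

\section{Preliminaries}
Algebraic groups are commutative and smooth, and subgroups are closed and reduced, unless we speak of subgroup schemes. For an irreducible subvariety $X$ of an algebraic group, $\gen{X}$ is the connected subgroup generated by $X-X$. For large $N$, the sum of $N$ copies of $X$ is dense in a coset of $\gen{X}$.

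If $E\subseteq\Omega$ are fields with $E$ algebraically closed, then the {\em locus} of an $\Omega$-point $w$ over $E$ is the smallest variety over $E$ that contains $w$. Its dimension is the transcendence degree $\td(w/E)$ of $E(w)$ over $E$.

\subsection{Semiabelian varieties}\label{sec:semi}
Let $G$ be a semiabelian variety over $\Fb$. The points of $G(\Fb)$ are exactly the torsion points of $G$ over any extension field, and torsion points are dense in every connected subgroup. Hence all connected subgroups over extension fields are defined over $\Fb$.

Extensions of an abelian variety by $\Gm$ are classified by points of the dual abelian variety, which over $\Fb$ have finite order. So $G$ is isogenous to a product of {\em simple} groups, that is, of copies of $\Gm$ and simple abelian varieties. In particular, each connected subgroup has a complement up to isogeny, and is the image of an endomorphism.

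Let $\F_q$ be a finite field over which $G$ and its endomorphisms are defined. Then all connected subgroups of powers of $G$, their quotients by connected subgroups, and all homomorphisms between such groups are defined over $\F_q$. We write $\Phi$ for the $q$-power Frobenius endomorphism of any of these groups. It is a bijective isogeny which commutes with all these homomorphisms.

\begin{lemma}\label{lem:pencil}
Let $\alpha,\beta:A\to A'$ be homomorphisms between such groups. Then $\dim(\alpha+\Phi^m\beta)(A)\geq\dim\beta(A)$ for all sufficiently large $m$.
\end{lemma}
\proof Let $S$ be a simple factor of $G$. Its Frobenius endomorphism $\Phi_S$ is central in the division algebra $\End(S)\otimes\Q$, and is not a root of unity. A homomorphism $\gamma:A\to A'$ induces a $\Q(\Phi_S)$-linear map $\gamma^*:\Hom(A',S)\otimes\Q\to\Hom(A,S)\otimes\Q$. The dimension of $\gamma(A)$ is a combination of the ranks of these maps, with positive weights that depend only on $S$. A nonzero minor of $\beta^*$ is the leading coefficient of the corresponding minor of $\alpha^*+T\beta^*$, and the latter vanishes at $T=\Phi_S^m$ for only finitely many $m$.\endproof

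For $w\in G(\Omega)$ with locus $X$ over $E$, put $\gen{w/E}:=\gen{X}$ and $\rk(w/E):=\dim\gen{X}$. Thus $\gen{w/E}$ is the smallest connected subgroup $H$ for which $w$ maps to an $E$-point of $G/H$. In particular, $w\in G^{[r]}$ if and only if $\rk(w/\Fb)\leq\dim G-r$. The following properties are immediate.
\begin{itemize}
\item[(R1)] $\gen{\phi(w)/E}=\phi(\gen{w/E})$ for each homomorphism $\phi$. So isogenies preserve $\rk$, as well as $\td$.
\item[(R2)] If $E\subseteq E'$ and $\td(w/E')=\td(w/E)$, then $\rk(w/E')=\rk(w/E)$.
\item[(R3)] If $\td((w,w')/E)=\td(w/E)+\td(w'/E)$, then $\rk((w,w')/E)=\rk(w/E)+\rk(w'/E)$.
\item[(R4)] $\rk(w/E)=\dim G$ if and only if $\phi(w)\notin S(E)$ for each nonzero $\phi:G\to S$ with $S$ simple.
\end{itemize}

\subsection{Formal subgroups}
Let $G$ be a connected algebraic group over a perfect field of characteristic $p$, and let $\widehat G$ be its completion at $0$. A {\em formal subgroup of dimension $b$} is a closed subgroup $B\subseteq\widehat G$ whose coordinate ring is a power series ring in $b$ variables. We write $G_{(m)}$ for the kernel of the $m$-th iterate of the relative Frobenius map, and put $B_{(m)}:=B\cap G_{(m)}$. This is a subgroup scheme of order $p^{mb}$. Let
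\[\rho_m:G\to G/B_{(m)}\]
be the quotient map, a purely inseparable isogeny.

We use the following standard facts, for which see \cite[Ch.~II]{Demazure}. The quotient $Q:=\widehat G/B$ is a formal group with coordinates $y_1,\ldots,y_c$, where $c=\dim G-b$, and the quotient map $\pi:\widehat G\to Q$ is formally smooth. It factors as $\pi=\pi_m\circ\rho_m$. The kernel of $\pi_m$ is the formal subgroup $B/B_{(m)}$, and the $j$-th Frobenius kernel of $B/B_{(m)}$ is $B_{(m+j)}/B_{(m)}$.

\subsection{Ultrapowers}
Given an ultrafilter on an index set, we say that a property holds for {\em almost all} $i$ if the set of such $i$ belongs to the ultrafilter. We write $K^*$ for the ultrapower of an algebraically closed field $K$. It is an algebraically closed field containing $K$, and a family of points $w_i$ of a variety over $K$ determines a $K^*$-point $w$. A polynomial identity holds for $w$ exactly if it holds for almost all $w_i$. If the points $v_i$ are dense in an irreducible variety $V$ over $K$, then we can choose the ultrafilter so that $v$ has locus $V$ over $K$. We then call $(v_i)$ a {\em generic family} in $V$.

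\section{Flocks along formal subgroups}
Let $M$ be a separably closed field of characteristic $p$. Then $E:=\bigcap_m M^{p^m}$ is perfect and separably closed, hence algebraically closed. The goal of this section is the following inequality.

\begin{theorem}\label{thm:flock}
Let $G$ be a connected algebraic group over $E$, let $B$ be a formal subgroup, and let $w\in G(M)$ have locus $X$ over $E$. Suppose that there are integers $e,c_0\geq0$ such that for all $m$,
\begin{enumerate}
\item $\rho_m(w)$ is a point over $M^{p^m}$; and
\item $[M^{p^m}(w):M^{p^m}]\geq p^{em-c_0}$.
\end{enumerate}
Then $\dim X\geq e$ and $\dim\gen{X}\leq\dim B+\dim X-e$. If $\dim X=e$, then the completion of $\gen{X}$ is contained in $B$.
\end{theorem}

We first prove this theorem, and then apply it to limits of algebraic subgroups.

\subsection{Tangent spaces}
Put $d:=\dim X$ and $X_m:=\rho_m(X)$. Let $L_m:=E(\rho_m(w))$ be the function field of $X_m$, with generic point $\xi_m=\rho_m(w)$. Then $L:=L_0\supseteq L_1\supseteq\cdots$. The $j$-th Frobenius map of $G/B_{(m)}$ factors through $G/B_{(m+j)}$, so $L_m^{p^j}\subseteq L_{m+j}$. By translation we regard $V_m:=T_{\xi_m}X_m$ as a subspace of $\Lie(G/B_{(m)})\otimes L_m$, and we define
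\[U_m:=d\pi_m(V_m)\otimes_{L_m}L\subseteq\Lie(Q)\otimes L.\]

\begin{example}\em
Let $G=\Ga^n$, and let $B$ be the completion of the coordinate subspace indexed by a set $I$. Then $\rho_m$ raises the coordinates in $I$ to the power $p^m$. In the notation of \cite{BDP}, the space $V_m$ is the member $V_{-me_I}$ of the Frobenius flock of $X$, and $U_m$ is its deletion $V_{-me_I}\setminus I$. The first flock axiom identifies this deletion with the contraction $V_{-(m+1)e_I}/I$, which is a subspace of $U_{m+1}$. \hfill$\clubsuit$
\end{example}

This monotonicity persists for arbitrary $B$.

\begin{lemma}\label{lem:mono}
For each $m$ we have $U_m\subseteq U_{m+1}$ and $[L_m:L_{m+1}]=p^{d-\dim U_m}$.
\end{lemma}
\proof The differential of $G/B_{(m)}\to G/B_{(m+1)}$ maps $V_m$ into $V_{m+1}\otimes L_m$, and its composition with $d\pi_{m+1}$ is $d\pi_m$. This gives the inclusion. The kernel of that differential is $\Lie(B_{(m+1)}/B_{(m)})=\ker d\pi_m$. So the space of derivations of $L_m$ over $L_{m+1}$ is $V_m\cap\ker d\pi_m$, of dimension $d-\dim U_m$. Since $L_m^p\subseteq L_{m+1}$, this dimension equals $\log_p[L_m:L_{m+1}]$.\endproof

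Let $r$ be the largest dimension of a space $U_m$, and fix $m$ with $\dim U_m=r$. Number the coordinates of $Q$ so that $dy_1,\ldots,dy_r$ are independent on $U_m$. For $n\geq m$, let $R'_n$ be the completed local ring of $X_n\otimes_E L_n$ at $\xi_n$. It is a power series ring in $d$ variables over $L_n$. We regard $y_1,\ldots,y_c$ as elements of $R'_n$ by pulling back along $x\mapsto\pi_n(x-\xi_n)$. As $U_n=U_m$, the elements $y_1,\ldots,y_r$ are part of a regular system of parameters of $R'_n$.

\begin{lemma}\label{lem:image}
There are $f_{r+1},\ldots,f_c\in E[[y_1,\ldots,y_r]]$ such that $y_i=f_i(y_1,\ldots,y_r)$ in $R'_m$ for all $i>r$.
\end{lemma}
\proof Put $R_n:=R'_n\otimes_{L_n}L$. The map $X_m\to X_{m+j}$ is finite, purely inseparable, and flat at the generic point. So $R_{m+j}$ is a subring of $R_m$, and by Lemma \ref{lem:mono}, $R_m$ is free of rank $p^{j(d-r)}$ over it. These inclusions respect the elements $y_i$.

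Write $R_m=L[[y_1,\ldots,y_r,u_1,\ldots,u_{d-r}]]$. The complete subring $R_{m+j}$ contains the $y_i$ and all $p^j$-th powers in $R_m$. Hence it contains
\[S_j:=L[[y_1,\ldots,y_r,u_1^{p^j},\ldots,u_{d-r}^{p^j}]].\]
Now $R_m$ has rank $p^{j(d-r)}$ over $S_j$ as well. So $R_{m+j}$ is integral over $S_j$ with the same fraction field, and $R_{m+j}=S_j$ because $S_j$ is normal. It follows that each $y_i$ lies in $\bigcap_jS_j=L[[y_1,\ldots,y_r]]$, say $y_i=f_i(y_1,\ldots,y_r)$.

The same identity holds in $R_n$ for each $n\geq m$. Expanding $y_i$ in a regular system of parameters of $R'_n$ that includes $y_1,\ldots,y_r$, we see that $f_i$ has its coefficients in $L_n$. By hypothesis (1) we have $L_n\subseteq M^{p^n}$, so that $\bigcap_nL_n=E$.\endproof

Let $Y\subseteq Q$ be defined by the equations $y_i=f_i(y_1,\ldots,y_r)$ for $i>r$. It is a smooth formal subscheme of dimension $r$ over $E$.

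\begin{lemma}\label{lem:group}
The map $\pi$ sends the completion of $\gen{X}$ into $Y$.
\end{lemma}
\proof Let $A$ be a local Artinian $E$-algebra. Let $x,x'\in X_m(A)$ be points which lie over the generic point of $X_m$ and agree modulo the maximal ideal of $A$. Then $x$ makes $A$ an $L_m$-algebra, and $x'$ defines an $L_m$-algebra homomorphism $R'_m\to A$. Since the coefficients of the $f_i$ lie in $E$, Lemma \ref{lem:image} gives
\begin{equation}\label{eq:diff}
\pi_m(x'-x)\in Y(A).
\end{equation}

We show that $Y$ is a subgroup. It suffices to check this over $L_m$, so let $A$ be a local Artinian $L_m$-algebra and let $z',z''\in Y(A)$. As $y_1,\ldots,y_r$ are part of a regular system of parameters of $R'_m$, there are $x',x''\in X_m(A)$ reducing to $\xi_m$ with $\pi_m(x'-\xi_m)=z'$ and $\pi_m(x''-\xi_m)=z''$. Then $z''-z'=\pi_m(x''-x')\in Y(A)$ by \eqref{eq:diff}.

Choose $N$ so that the sum map from $X_m^N$ to a coset of $\gen{X_m}$ is dominant, and extend scalars to the function field of $X_m^N$. Let $(\eta_1,\ldots,\eta_N)$ be the generic point. For Artinian points $x_j$ of $X_m$ reducing to $\eta_j$, we have
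\[\pi_m\Big(\sum_j x_j-\sum_j\eta_j\Big)=\sum_j\pi_m(x_j-\eta_j)\in Y.\]
The sum map is flat at the generic point, so it induces an injection on completed local rings there. Hence $\pi_m$ sends the completion of $\gen{X_m}=\rho_m(\gen{X})$ into $Y$.\endproof

\begin{proof}[Proof of Theorem \ref{thm:flock}]
Since $L_n\subseteq M^{p^n}$, we have $[L:L_n]\geq[M^{p^n}(w):M^{p^n}]\geq p^{en-c_0}$. By Lemma \ref{lem:mono}, $\log_p[L:L_n]=n(d-r)+O(1)$. Therefore $0\leq r\leq d-e$. By Lemma \ref{lem:group}, the completion of $\gen{X}$ lies in $\pi^{-1}(Y)$. This has dimension $\dim B+r$, and equals $B$ if $r=0$.
\end{proof}

\subsection{Limits of algebraic subgroups}\label{sec:limits}
Let $k\subseteq K$ be algebraically closed fields of characteristic $p$, and let $M_i$ be separably closed fields with $k\subseteq M_i\subseteq K$. Their ultraproduct $M\subseteq K^*$ is separably closed, and $M^{p^m}$ is the ultraproduct of the fields $M_i^{p^m}$. So $E=\bigcap_mM^{p^m}$ contains $k^*$.

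\begin{lemma}\label{lem:limit}
Let $G$ be a connected algebraic group over $\F_q$, and let $H_i$ be connected subgroups of dimension $b$ defined over $\F_q$. There is a formal subgroup $B$ of dimension $b$ such that for each $m$, we have $B_{(m)}=(H_i)_{(m)}$ for almost all $i$. If $w_i\in G(M_i)$ lies in $H_i(K)+G(k)$ for almost all $i$, then $w$ and $B$ satisfy hypothesis (1) of Theorem \ref{thm:flock}.
\end{lemma}
\proof The coordinate ring of $G_{(m)}$ over $\F_q$ is a finite set. So almost all $(H_i)_{(m)}$ equal the same subgroup scheme $N_m$, which has order $p^{mb}$. We have $N_{m+1}\cap G_{(m)}=N_m$, and we let $B$ be the union of the $N_m$. Its coordinate ring has embedding dimension $b$, and the $p^m$-th Frobenius power of its maximal ideal has colength $p^{mb}$. It is therefore a power series ring in $b$ variables.

Write $w_i=h_i+a_i$ with $a_i\in G(k)$ and $h_i\in H_i(M_i)$. For almost all $i$, the restriction of $\rho_m$ to $H_i$ is the $m$-th relative Frobenius map onto its image. So $\rho_m(h_i)$ is a point over $M_i^{p^m}$, and so is $\rho_m(w_i)$.\endproof

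Hypothesis (2) holds in the following two situations.
\begin{itemize}
\item[(H1)] It holds with $e=1$ if $w\notin G(E)$. Indeed, some element of $E(w)$ then lies in $M^{p^j}\setminus M^{p^{j+1}}$ for some $j$, and this element has degree $p^{m-j}$ over $M^{p^m}$ for all $m\geq j$.
\item[(H2)] It holds if $M_i$ is the separable closure of $k(w_i)$ and $\td(w_i/k)\geq e$ for almost all $i$. Indeed, $M_i^{p^m}(w_i)=M_i$ then has degree at least $p^{em}$ over $M_i^{p^m}$.
\end{itemize}
If $G$ is a semiabelian variety over $\Fb$, we write $\rk^*(w)$ for the common value of almost all $\rk(w_i/k)$. Taking $H_i=\gen{w_i/k}$ in Lemma \ref{lem:limit}, we obtain from Theorem \ref{thm:flock}:

\begin{corollary}\label{cor:schanuel}
Let $G$ be a semiabelian variety over $\Fb$, and let $w\in G(M)$ satisfy hypothesis (2) for some $e$. Then $\td(w/E)\geq e$ and
\[\rk(w/E)\leq\rk^*(w)+\td(w/E)-e.\]
\end{corollary}

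\section{Curves in semiabelian varieties}
We can now state our main result.

\begin{theorem}\label{thm:curve}
Let $G$ be a semiabelian variety over $\Fb$, let $K\supseteq\Fb$ be algebraically closed, and let $C\subseteq G_K$ be an irreducible closed curve. The following are equivalent:
\begin{enumerate}
\item $C(K)\cap G^{[2]}$ is infinite; and
\item there is a connected subgroup $H\subseteq G$ of codimension at least $2$ such that $C/H$ is defined over $\Fb$.
\end{enumerate}
\end{theorem}

Assume (2). If $C/H$ is a point, then it is a torsion point and $C\subseteq G^{[2]}$. If it is a curve, then infinitely many of its $\Fb$-points lift to $C$, and the lifts lie in $G^{[2]}$. This proves (2)$\Rightarrow$(1). For the converse, we reduce to transcendence degree $1$, and then distinguish two cases according to the inseparability of the points. We put $g:=\dim G$.

\subsection{Reduction to transcendence degree one}
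\begin{lemma}\label{lem:line}
Let $K_0$ be algebraically closed, of finite positive transcendence degree over $\Fb$. There are algebraically closed fields $K'\supseteq K_0$ and $k\subseteq K'$ such that $K'$ has transcendence degree $1$ over $k$, and $k\cap K_0=\Fb$.
\end{lemma}
\proof Let $s_1,\ldots,s_n$ be a transcendence basis of $K_0$, and let $\lambda_2,\ldots,\lambda_n$ be algebraically independent over $K_0$. Let $K'$ be an algebraic closure of $K_0(\lambda_2,\ldots,\lambda_n)$. Let $k$ be the algebraic closure of the subfield generated by the $\lambda_j$ and the elements $b_j:=s_j-\lambda_js_1$. Counting transcendence degrees shows that $s_1$ is a transcendence basis of $K'$ over $k$.

Suppose that $a\in k\cap K_0$ is transcendental over $\Fb$. Pick a nonzero polynomial $f$ over $\Fb$ with $f(a,s_1,\ldots,s_n)=0$. The polynomial $f(a,T,b_2+\lambda_2T,\ldots,b_n+\lambda_nT)\in k[T]$ vanishes at $s_1$, so it is zero. Replacing $T$ by $s_1+T$ gives $f(a,s_1+T,s_2+\lambda_2T,\ldots,s_n+\lambda_nT)=0$. But $T,\lambda_2T,\ldots,\lambda_nT$ are algebraically independent over $K_0$, so $f(a,\cdot)$ is the zero polynomial. This is a contradiction.\endproof

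The implication (1)$\Rightarrow$(2) follows from the next statement.

\begin{theorem}\label{thm:relative}
Let $k\subseteq K$ be algebraically closed fields of characteristic $p$, with $K$ of transcendence degree $1$ over $k$. Let $G$ be a semiabelian variety over $\Fb$. Suppose that an irreducible curve $C\subseteq G_K$ has infinitely many points $v_i$ with $\rk(v_i/k)\leq g-2$. Then $C/H$ is defined over $k$ for some connected subgroup $H$ of codimension at least $2$.
\end{theorem}

Indeed, assume (1), and let $C$ be defined over an algebraically closed field $K_0$ of finite transcendence degree. If $K_0=\Fb$, or if $C$ lies in a subgroup of codimension at least $2$, then (2) is clear. Otherwise each such subgroup meets $C$ in finitely many points, so all points of $C\cap G^{[2]}$ are defined over $K_0$. We apply Theorem \ref{thm:relative} to the fields of Lemma \ref{lem:line}. The resulting variety $C/H$ is defined over $k$ and over $K_0$, hence over $k\cap K_0=\Fb$.

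We turn to the proof of Theorem \ref{thm:relative}. Choose the ultrafilter so that $(v_i)$ is a generic family in $C$. Then $\td(v/K)=1$, $\td(v/k)\leq2$ and $\rk^*(v)\leq g-2$.

\begin{lemma}\label{lem:generate}
It suffices to prove Theorem \ref{thm:relative} when $\rk(v/k)=g$.
\end{lemma}
\proof Let $N:=\gen{v/k}$. Then $C\subseteq a+N$ for some $a\in G(k)$, and $\gen{v_i/k}\subseteq N$ for all $i$. If $\dim N\leq g-2$, take $H=N$. Suppose that $\dim N=g-1$. If some $H:=\gen{v_i/k}$ has dimension $g-2$, then $C/H$ lies on the irreducible curve $(a+N)/H$ over $k$, and contains the image of $v_i$, which is a $k$-point. So $C/H$ is that curve or that point. Otherwise $\rk(v_i/k)\leq\dim N-2$ for all $i$, and we may pass to $C-a\subseteq N$.\endproof

We assume from now on that $\rk(v/k)=g$.

\begin{lemma}\label{lem:descent}
Suppose that $E'\subseteq K^*$ is an algebraically closed field with $k\subseteq E'$, $K\not\subseteq E'$ and $\rk(v/E')\leq g-2$. Then $H:=\gen{v/E'}$ satisfies the conclusion of Theorem \ref{thm:relative}.
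\end{lemma}
\proof As $K$ has transcendence degree $1$ over $k$ and $K\not\subseteq E'$, the fields $K$ and $E'$ are algebraically independent over $k$. The image of $v$ in $G/H$ is an $E'$-point. Its locus over $K$, which is $C/H$, is therefore the base change of its locus over $k$.\endproof

It remains to find such a field $E'$. By (R1), we may replace $G$ by an isogenous group. Splitting off $\gen{C}$, we may thus assume that
\[G=G_1\times G_2,\qquad C=C_1\times\{y\},\qquad v=(x,y),\]
where $\gen{C_1}=G_1$ and $y\in G_2(K)$. Then $\rk(x/K)=\dim G_1$ and $\rk(y/k)=\dim G_2$.

Fix $q$ for $G$ as in Section \ref{sec:semi}. Choose $t\in K\setminus k$, and let $K^s$ be the separable closure of $k(t)$ in $K$. Let $m_i\geq0$ be the least integer such that $v_i$ is a point over
\[M_i:=(K^s)^{1/q^{m_i}},\]
and define $M$ and $E$ as in Section \ref{sec:limits}. Let $\overline M$ be the algebraic closure of $M$ in $K^*$, which is purely inseparable over $M$. By Corollary \ref{cor:schanuel} and (H1), for any semiabelian variety $A$ over $\Fb$ we have
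\begin{equation}\label{eq:key}
\rk(w/E)\leq\rk^*(w)+\td(w/E)-1\qquad\text{for all }w\in A(\overline M)\setminus A(E).
\end{equation}
Here we may allow $\overline M$ in place of $M$, because a power of a Frobenius endomorphism moves $w$ into $A(M)$ without changing any of the terms.

\subsection{Bounded inseparability}
\begin{lemma}\label{lem:bounded}
If almost all $m_i$ are equal, then $E'=E$ satisfies the hypotheses of Lemma \ref{lem:descent}.
\end{lemma}
\proof Since $t\notin(K^s)^p$, we have $t\notin E$. If $v\in G(E)$, there is nothing more to prove. Otherwise \eqref{eq:key} gives $\rk(v/E)\leq g-3+\td(v/E)$. If $\td(v/E)=2$, then $\td(v/E)=\td(v/k)$, and $\rk(v/E)=g$ by (R2). This contradicts the inequality. So $\td(v/E)=1$ and $\rk(v/E)\leq g-2$.\endproof

\subsection{Unbounded inseparability}
Now assume that for each $m$, we have $m_i>m$ for almost all $i$. Then $t\in E$, so $K\subseteq E$. By the minimality of the $m_i$, the point $v$ is not defined over $M^q$, so $v\notin G(E)$. Hence $\td(x/E)=1$, and $\rk(x/E)=\dim G_1$ by (R2).

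Let $\sigma$ be the automorphism of $K^*$ which raises the $i$-th component to the power $q^{m_i}$. It maps $k^*$ onto itself. On the points of the groups of Section \ref{sec:semi}, it acts by $(w_i)\mapsto(\Phi^{m_i}w_i)$. Let $P$ be the algebraic closure of $k^*(t)$ in $K^*$, and put $P':=\sigma^{-1}(P)$. Both fields have transcendence degree $1$ over $k^*$. Since $\sigma^{-1}(t)\in M\setminus M^p$, we have
\[K\subseteq P\subseteq E,\qquad P'\subseteq\overline M,\qquad P'\cap E=k^*.\]
In particular $K\not\subseteq P'$. We will show that $E'=P'$ is the field that we need. Let $\Theta\subseteq\overline M$ be the algebraic closure of the compositum $PP'$. It has transcendence degree $1$ over $P$ and is not contained in $E$, so $\Theta\cap E=P$.

\begin{lemma}\label{lem:twist}
We have $x\in G_1(\Theta)$.
\end{lemma}
\proof We twist the constant factor, putting $y':=\sigma^{-1}(y)\in G_2(P')$ and $w:=(x,y')$. The isogeny $\mathrm{id}\times\Phi^{m_i}$ maps $w_i$ to $v_i$, so $\rk^*(w)\leq g-2$. Using (R2) twice, we find
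\[\rk(y'/E)=\rk(y'/k^*)=\rk(y/k^*)=\rk(y/k)=\dim G_2.\]
Moreover $\td(y'/E)\leq1$. If $\td(w/E)=2$, then $\rk(w/E)=g$ by (R3), contradicting \eqref{eq:key}. So $\td(w/E)=1$, and \eqref{eq:key} gives $\rk(w/E)\leq g-2$.

Let $A:=G/\gen{w/E}$, so that $\dim A\geq2$, and let $\psi_j:G_j\to A$ be the components of the quotient map. Then
\[\psi_1(x)+\psi_2(y')=a\in A(E).\]
The image of $x$ in $A/\psi_2(G_2)$ is an $E$-point, and $G_1$ maps onto this quotient. As $\rk(x/E)=\dim G_1$, it follows that $\psi_2$ is surjective. So the locus $Z$ of $-\psi_2(y')$ over $E$ is a curve with $\gen{Z}=A$. It is defined over $k^*$, because $P'$ and $E$ are algebraically independent over $k^*$. Its stabilizer is finite, since otherwise $Z$ would be a coset of a one-dimensional subgroup.

The locus of $\psi_1(x)$ over $E$ is $Z+a$, and it is also the closure of $\psi_1(C_1)$. The points $a'$ for which $Z+a'$ equals this closure form a finite variety defined over $P$. Hence $a\in A(P)$, and $\psi_1(x)\in A(\Theta)$. Finally, $\psi_1$ is not constant on $C_1$, so $x$ is algebraic over $K(\psi_1(x))$.\endproof

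\begin{lemma}\label{lem:unbounded}
We have $\rk(v/P')\leq g-2$.
\end{lemma}
\proof Call a point of a semiabelian variety $A$ {\em split} if it lies in $A(P)+A(P')$. A point is split exactly if its image under an isogeny is. Let $G_4$ be a quotient of $G_1$ by a connected subgroup, of maximal dimension such that the image $x_4$ of $x$ is split. Complete this quotient map to an isogeny $G_1\to G_3\times G_4$, and let $x_3$ be the image of $x$ in $G_3$. By maximality, $\psi(x_3)$ is not split for any nonzero homomorphism $\psi$ from $G_3$ to a simple group.

The point $u:=(x_4,y)$ of $G_5:=G_4\times G_2$ is split, so $u=z+\sigma(z')$ with $z,z'\in G_5(P')$. Let $A:=\gen{(z,z')/k^*}\subseteq G_5\times G_5$, with projections $\alpha,\beta:A\to G_5$. Subtracting a $k^*$-point from $(z,z')$, we obtain $b\in A(P')$ such that $\rk(b/k^*)=\dim A$ and
\begin{equation}\label{eq:split}
u=\alpha(b)+\sigma(\beta(b))+a\qquad\text{for some }a\in G_5(k^*).
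\end{equation}

We claim that $w:=(x_3,b)$ satisfies $\rk(w/E)=\dim G_3+\dim A$. Suppose that $\psi(x_3)+\psi'(b)\in S(E)$ for homomorphisms $\psi,\psi'$ to a simple group $S$. By Lemma \ref{lem:twist}, this point is defined over $\Theta\cap E=P$. So $\psi(x_3)$ is split, and $\psi=0$. Then $\psi'(b)$ is defined over $P'\cap E=k^*$, and $\psi'=0$. The claim follows from (R4).

As $w$ is a $\Theta$-point, we have $\td(w/E)\leq1$. So \eqref{eq:key} gives $\rk^*(w)=\dim G_3+\dim A$; this is also true if $G_3\times A$ is trivial. Thus $\gen{w_i/k}=G_3\times A$ for almost all $i$. By \eqref{eq:split} and (R1), for almost all $i$ we get
\[g-2\geq\rk(v_i/k)=\dim G_3+\dim(\alpha+\Phi^{m_i}\beta)(A).\]
Since the $m_i$ are unbounded, Lemma \ref{lem:pencil} shows that $\beta(A)$ has codimension at least $2$ in $G_5$. The point $\sigma(\beta(b))$ lies in $\beta(A)$. So by \eqref{eq:split}, the image of $v$ in $G_5/\beta(A)$ is a $P'$-point.\endproof

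Lemmas \ref{lem:descent}, \ref{lem:bounded} and \ref{lem:unbounded} prove Theorem \ref{thm:relative}, and hence Theorem \ref{thm:curve}.

\begin{corollary}\label{cor:masser}
An irreducible curve $C\subseteq\Gm^n$ over $K$ has infinitely many points satisfying two independent multiplicative relations if and only if there are two multiplicatively independent monomials, not both constant on $C$, which are algebraically dependent over $\F_p$ on $C$. In particular, Masser's conjecture holds.
\end{corollary}
\proof Two such monomials map $C$ to a curve in $\Gm^2$ defined over $\Fb$, which gives condition (2) of Theorem \ref{thm:curve}. Conversely, let $H$ be as in (2). If $C/H$ is a curve, take two independent characters of $\Gm^n/H$, one of which is not constant on it. If $C/H$ is a point, take one nontrivial character of $\Gm^n/H$ and any monomial which is not constant on $C$.\endproof

\section{Higher dimensions and additive groups}
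In this section $K$ is any algebraically closed field of characteristic $p$. For an irreducible variety $V\subseteq G_K$, its {\em $\Fb$-closure} is the smallest subvariety defined over $\Fb$ that contains $V$. We will use (H2) with $k=\Fb$, by way of the following lemma.

\begin{lemma}\label{lem:spread}
Let $V$ have dimension $d$ and $\Fb$-closure $X$, and let $(v_i)$ be a generic family in $V$. Then $\td(v/\Fb)=\dim X$, and $\td(v_i/\Fb)\geq\dim X-d$ for almost all $i$.
\end{lemma}
\proof The locus of $v$ over $\Fb$ is $X$. Let $V$ be defined over $\Fb(s)$ for a finite tuple $s$, and put $n:=\td(s/\Fb)$. Then $s$ has transcendence degree $j:=n+d-\dim X$ over $\Fb(v)$. So there is a subtuple $s'$ of length $j$ such that each entry of $s$ is a root of a nonzero polynomial over $\Fb(v,s')$. For almost all $i$, these relations specialize to nonzero relations over $\Fb(v_i,s')$. Then $\td(v_i/\Fb)\geq n-j=\dim X-d$.\endproof

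\subsection{Subvarieties of any dimension}
For $G=\Gm^n$, the hypothesis of the next theorem says that any $d+1$ multiplicatively independent monomials are algebraically independent over $\F_p$ on $V$.

\begin{theorem}\label{thm:higher}
Let $G$ be a semiabelian variety over $\Fb$, and let $V\subseteq G_K$ be irreducible of dimension $d$, with $\Fb$-closure $X$. Suppose that
\[\dim X/H\geq\min\{d+1,\dim G/H\}\]
for each connected subgroup $H$. Then $V(K)\cap G^{[d+1]}$ is not Zariski dense in $V$.
\end{theorem}
\proof Suppose that $(v_i)$ is a generic family in $V$ with all $v_i\in G^{[d+1]}$. Let $k=\Fb$, let $M_i$ be the separable closure of $\Fb(v_i)$, and put $e:=\dim X-d$. By Lemma \ref{lem:spread} and (H2), Corollary \ref{cor:schanuel} applies to $v$. Let $H:=\gen{v/E}$. The image of $v$ in $G/H$ is an $E$-point, so
\[e\leq\td(v/E)\leq\dim X-\dim X/H.\]
Hence $\dim X/H\leq d$. Moreover,
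\[\dim H\leq(\dim G-d-1)+(\dim X-\dim X/H)-e=\dim G-1-\dim X/H,\]
so that $\dim X/H<\dim G/H$. This contradicts the hypothesis.\endproof

Call $V$ {\em nondegenerate} if $\dim V/H=\min\{d,\dim G/H\}$ for each connected subgroup $H$. For such varieties we again obtain an exact criterion, which is a counterpart of Habegger's result in characteristic $0$ \cite{Habegger}.

\begin{corollary}\label{cor:nondeg}
If $V$ is nondegenerate, then $V(K)\cap G^{[d+1]}$ is Zariski dense in $V$ if and only if $V/H$ is defined over $\Fb$ for some connected subgroup $H$ of codimension at least $d+1$.
\end{corollary}
\proof If there is such an $H$, then the points of $V$ lying over $\Fb$-points of $V/H$ are dense. Conversely, if the intersection is dense, then Theorem \ref{thm:higher} gives an $H$ with $\dim V/H\leq\dim X/H<\min\{d+1,\dim G/H\}$. Nondegeneracy forces $\dim V/H=\dim X/H=d<\dim G/H$. So $V/H$ is the base change of $X/H$.\endproof

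\subsection{Additive groups}
Let $\mathcal R:=\F_p[F]$ be the commutative ring of endomorphisms of $\Ga$ generated by $F:x\mapsto x^p$. A {\em form} is a homomorphism $\Ga^n\to\Ga$ given by a vector in $\mathcal R^n$. Subgroups of $\Ga^n$ move in families, so the preceding proof does not apply directly.

\begin{theorem}\label{thm:additive}
Let $C\subseteq\Ga^n$ be an irreducible curve over $K$. Suppose that any two $\mathcal R$-linearly independent forms are algebraically independent over $\F_p$ on $C$. Then only finitely many points of $C$ are common zeros of two $\mathcal R$-linearly independent forms.
\end{theorem}
\proof Suppose that $(v_i)$ is a generic family of such points. Let $X$ be the $\Fb$-closure of $C$, and put $e:=\dim X-1$. Let the rows of $\phi_i\in\mathcal R^{2\times n}$ be a basis of the saturation of the submodule spanned by two independent forms that vanish at $v_i$. Then $\phi_i(v_i)\in\Fb^2$, and $\phi_i$ has rank $2$ modulo $F$.

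The group $G:=\gen{X}$ is defined over some $\F_q$. By hypothesis $\phi_i$ is dominant on $X$, so it is surjective on $G$. Hence the reduced identity component $H_i$ of $G\cap\ker\phi_i$ has codimension $2$ in $G$, and it is defined over $\F_q$. Fix $a\in X(\Fb)$, and put $w_i:=v_i-a$. Then $w_i\in H_i(K)+G(\Fb)$. Let $k=\Fb$, let $M_i$ be the separable closure of $\Fb(w_i)$, and let $B$ be the formal subgroup of Lemma \ref{lem:limit}. By Lemma \ref{lem:spread} and (H2), Theorem \ref{thm:flock} applies to the locus $X'$ of $w$ over $E$.

We have $e\leq\dim X'\leq e+1$. If $\dim X'=e+1$, then $X'=X-a$, and the theorem gives $\dim G\leq\dim B+1=\dim G-1$. So $\dim X'=e$, and the completion of $\gen{X'}$ lies in $B$.

Let $\phi\in\F_p[[F]]^{2\times n}$ be the matrix each of whose coefficients agrees with that of almost all $\phi_i$. It has rank $2$, and defines a homomorphism of formal groups. It kills $B$, since on $B_{(m)}$ it agrees with almost all $\phi_i$. If $\phi$ kills the completions of two connected subgroups of $\Ga^n$ over $E$, then it kills the completion of their sum, because the sum map is faithfully flat. So there is a largest such subgroup $H$, and it contains $\gen{X'}$.

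Being stable under all automorphisms of $E$, the group $H$ is defined over $\F_p$. A smooth connected subgroup of a vector group over a perfect field is a vector group \cite[App.~B]{CGP}. Hence $H$ is the image of a matrix $h\in\mathcal R^{n\times j}$ for some $j$, and $\phi h=0$. It follows that $h$ has rank at most $n-2$ over $\F_p((F))$, and therefore over $\F_p(F)$. So there is a $\psi\in\mathcal R^{2\times n}$ of rank $2$ with $\psi h=0$.

Now $\psi$ is constant on $X'$, so $\psi(v)\in E^2$. Consequently
\[\td(\psi(v)/\Fb)\leq\td(v/\Fb)-\td(v/E)=\dim X-e=1.\]
The rows of $\psi$ are thus algebraically dependent over $\F_p$ on $C$, a contradiction.\endproof

\section{Final remarks}
Theorem \ref{thm:curve} and Corollary \ref{cor:nondeg} might suggest that $V\cap G^{[d+1]}$ can only be dense if some quotient of $V$ is a proper subvariety defined over $\Fb$. For degenerate surfaces this is false.

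\begin{example}\em
Let $b=(\lambda_1,\lambda_2,\lambda_3)$ be three sufficiently general affine-linear forms in two variables over $\Fb$, with coefficients in $\F_q$, and let $s\in K\setminus\Fb$. Consider the surface
\[V:=\{(b(t_1,s),b(s,t_2)):t_1,t_2\in K\}\cap\Gm^6.\]
At $(t_1,t_2)=(s^{1/q^m},s^{q^m})$, the second block of coordinates is the $q^m$-th power of the first. These points lie in $(\Gm^6)^{[3]}$. They are dense in $V$, since no nonzero polynomial over $\Fb$ vanishes at $(s^{1/q^m},s,s^{q^m})$ for infinitely many $m$.

Now view $t_1,s,t_2$ as coordinates on $\mathbb P^3$ over $\Fb$. The six forms and the plane at infinity give seven planes. Any three of them cross transversally at a point on none of the others, unless they all belong to $\{1,2,3,\infty\}$ or all to $\{4,5,6,\infty\}$. Three multiplicatively independent monomials have a $3\times7$ matrix of orders along these planes, of rank $3$. If the columns of such a transversal triple are independent, then the monomials are algebraically independent, as their leading terms at the crossing point show. So for algebraically dependent monomials, each basis of columns lies in one of the two quadruples. By basis exchange the three remaining columns vanish, and the monomials span the characters of one block over $\Q$.

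It follows that any algebraically dependent set of at most three multiplicatively independent monomials spans a block, and then $s$ is algebraic over it. But if a quotient of $V$ were a proper subvariety defined over $\Fb$, there would be such a set over which $s$ is transcendental. \hfill$\clubsuit$
\end{example}

We do not know the exact criterion for degenerate varieties of dimension at least $2$. The example shows that it must allow for different factors of $V$ to be matched by powers of the Frobenius map.

Our proofs use that the ambient group is defined over $\Fb$. They say nothing about non-isotrivial abelian varieties, or about the analogous conjecture for Carlitz modules \cite{BM2}. They also give no bound on the number of exceptional points. Such a bound would seem to require an estimate, uniform in $B$, for the step at which the tangent spaces $U_m$ stabilize.

\begin{thebibliography}{99}
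\bibitem{AV} D.~Abramovich and J.~F.~Voloch. Toward a proof of the Mordell--Lang conjecture in characteristic $p$. {\em Int. Math. Res. Not.} 1992, no.~5, 103--115.
\bibitem{Ax} J.~Ax. Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups. {\em Amer. J. Math.} 94 (1972), 1195--1204.
\bibitem{BKS} F.~Barroero, L.~K\"uhne and H.~Schmidt. Unlikely intersections of curves with algebraic subgroups in semiabelian varieties. {\em Selecta Math.} 29 (2023).
\bibitem{BNS} G.~Binyamini, D.~Novikov and F.~M.~Saettone. Ax--Schanuel for the Drinfeld $j$-function. arXiv:2609.37595, 2026.
\bibitem{BDP} G.~P.~Bollen, J.~Draisma and R.~Pendavingh. Algebraic matroids and Frobenius flocks. {\em Adv. Math.} 323 (2018), 688--719.
\bibitem{BMZ99} E.~Bombieri, D.~Masser and U.~Zannier. Intersecting a curve with algebraic subgroups of multiplicative groups. {\em Int. Math. Res. Not.} 1999, no.~20, 1119--1140.
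\bibitem{BMZ07} E.~Bombieri, D.~Masser and U.~Zannier. Anomalous subvarieties---structure theorems and applications. {\em Int. Math. Res. Not.} 2007, no.~19, rnm057.
\bibitem{BMZ08} E.~Bombieri, D.~Masser and U.~Zannier. On unlikely intersections of complex varieties with tori. {\em Acta Arith.} 133 (2008), 309--323.
\bibitem{BM} W.~D.~Brownawell and D.~Masser. Unlikely intersections for curves in additive groups over positive characteristic. {\em Proc. Amer. Math. Soc.} 145 (2017), 4617--4627.
\bibitem{BM2} W.~D.~Brownawell and D.~Masser. Unlikely intersections for curves in products of Carlitz modules. {\em Math. Z.} 302 (2022).
\bibitem{CGP} B.~Conrad, O.~Gabber and G.~Prasad. {\em Pseudo-reductive groups}. Second edition, Cambridge University Press, 2015.
\bibitem{Demazure} M.~Demazure. {\em Lectures on $p$-divisible groups}. Lecture Notes in Math. 302, Springer, 1972.
\bibitem{GM} D.~Ghioca and R.~Moosa. Division points on subvarieties of isotrivial semi-abelian varieties. {\em Int. Math. Res. Not.} 2006.
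\bibitem{Habegger} P.~Habegger. On the bounded height conjecture. {\em Int. Math. Res. Not.} 2009, no.~5, 860--886.
\bibitem{Hrushovski} E.~Hrushovski. The Mordell--Lang conjecture for function fields. {\em J. Amer. Math. Soc.} 9 (1996), 667--690.
\bibitem{Kirby} J.~Kirby. The theory of the exponential differential equations of semiabelian varieties. {\em Selecta Math.} 15 (2009), 445--486.
\bibitem{Kowalski} P.~Kowalski. Ax--Schanuel condition in arbitrary characteristic. {\em J. Inst. Math. Jussieu} 18 (2019), 1157--1213.
\bibitem{Lindstrom} B.~Lindstr\"om. On the algebraic characteristic set for a class of matroids. {\em Proc. Amer. Math. Soc.} 95 (1985), 147--151.
\bibitem{Masser} D.~Masser. Unlikely intersections for curves in multiplicative groups over positive characteristic. {\em Q. J. Math.} 65 (2014), 505--515.
\bibitem{Maurin} G.~Maurin. Courbes alg\'ebriques et \'equations multiplicatives. {\em Math. Ann.} 341 (2008), 789--824.
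\bibitem{MS} R.~Moosa and T.~Scanlon. $F$-structures and integral points on semiabelian varieties over finite fields. {\em Amer. J. Math.} 126 (2004), 473--522.
\bibitem{Pink} R.~Pink. A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang. Preprint, 2005.
\bibitem{Zilber} B.~Zilber. Exponential sums equations and the Schanuel conjecture. {\em J. London Math. Soc.} 65 (2002), 27--44.
\end{thebibliography}
\end{document}
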